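\documentclass[reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\res}{res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[The inner arctic curve of the six-vertex model]
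{Inner arctic curve of the six-vertex model and
the Tracy--Widom distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We represent the joint distribution of heights in the antiferroelectric
six-vertex model with domain wall boundary conditions as a Gaussian average of
determinants. From this representation we prove that, for a sufficiently large
weight $c$, the boundary of the central antiferroelectric region has
Tracy--Widom fluctuations on the scale $N^{1/3}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fine asymptotics of a correlation function usually come from a determinant.
For the six-vertex model with domain wall boundary conditions (DWBC) at the
free-fermion point, Kitaev and Pronko \cite{KP} used a Fredholm determinant to
expand the emptiness formation probability (EFP) on both sides of the arctic
curve. They also explained how the two expansions are joined by the
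Tracy--Widom distribution. Away from that point the model has a feature which is
absent for free-fermion weights. In the antiferroelectric regime a third phase
occupies the centre of the lattice, and it is bounded by a second, inner, arctic
curve.

In this paper we obtain a determinant representation for the joint distribution
of any number of heights, valid in the whole antiferroelectric regime. We apply
it to the inner curve. We show that at sufficiently low temperature the steps
which bound the antiferroelectric region have Airy statistics.

The inner curve differs from the outer one in that the ordered phase behind it
is not frozen. There is no extreme lattice path to follow, and the steps have to
be separated from thermal fluctuations of the same height. The corner cut out by
a point of the curve also contains a number of paths of order $N$. Their
interaction thus moves the curve by a distance of order $N$ at any fixed
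temperature, and we have to sum its effect exactly.

\subsection{The model}

Label the faces of the $N\times N$ lattice by $p=(r,s)$, $0\le r,s\le N$, where
$r$ is counted from the left and $s$ from the top. A configuration with DWBC
\cite{K82} is a height function $H(p)$ which changes by $\pm1$ between adjacent
faces and satisfies
\[
H(r,0)=r,\quad H(0,s)=s,\quad H(r,N)=N-r,\quad H(N,s)=N-s.
\]
A vertex has weight $a$ if the heights to its north-west and south-east differ,
weight $b$ if those to its north-east and south-west differ, and weight $c$
otherwise. The probability of a configuration is proportional to the product of
its weights. We also use
\[
h(p)=\tfrac12\big(r+s-H(p)\big),
\]
which is the sum of the entries of the corresponding alternating sign matrix in
its top left $s\times r$ corner. The EFP is $\Prob(h(p)=0)$.

The antiferroelectric regime is $c>a+b$. Up to a common factor we then have
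\begin{equation}\label{weights}
a=\sqrt t\,(\varepsilon^{-1}-\varepsilon),\qquad
b=\varepsilon-t\varepsilon^{-1},\qquad c=1-t,\qquad 0<t<\varepsilon^2<1,
\end{equation}
so that $\Delta=(a^2+b^2-c^2)/2ab=-(1+t)/2\sqrt t$. We define
$\omega\in(0,1)$ by $t^\omega=\varepsilon^2$.

The partition function is Izergin's determinant \cite{I}. Its asymptotics in
this regime contains a theta function \cite{ZJ,BL}. The central region was
observed numerically in \cite{SZ,AR}, and the outer arctic curve was predicted
in \cite{CPZ}. Bufetov \cite{Bu} has announced the limit shape, including an
equation for the inner curve.

Fluctuations of the outer curve were determined at the ice point by Li
\cite{Li}, who proved a conjecture of Colomo and Pronko \cite{CP25}, and by Liao
\cite{Liao}. Liao and Zhang \cite{LZ} treated all weights with
$c\ge\max(a,b)$. They state the fluctuations of the inner curve as an open
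problem \cite[Sect.~1.6]{LZ}. To our knowledge, Airy statistics at a boundary of
this type has so far been proved only for dimer models, beginning with the
two-periodic Aztec diamond \cite{CJ,BCJ}.

\subsection{Distribution of heights}

Let $p_i=(r_i,s_i)$, $i=1,\dots,m$, be faces with $s_1\le\dots\le s_m$, and let
$j_1,\dots,j_m$ be nonnegative integers. Let $\gamma$, $\gamma'$, $\gamma''$,
with any indices, be independent standard complex Gaussian variables. Put
$\alpha_n=(t^{|n|}/|n|)^{1/2}$ and define the fields
\begin{equation}\label{fields}
\begin{gathered}
\varphi_i(u)=\sum_{n\ne0}\alpha_n\gamma_{i,n}u^{-n},\qquad
\chi_i(u)=\sum_{n\ge1}\alpha_n\big(\gamma'_{i,n}u^n+\bar\gamma'_{i,n}u^{-n}\big),\\
\psi_i(u)=\sum_{n\ne0}\sgn(n)\alpha_n\bar\gamma_{i,n}u^n
+\sum_{n\ge1}\alpha_n\Big(\sum_{l<i}\gamma''_{il,n}u^n
+\sum_{l>i}\bar\gamma''_{li,n}u^{-n}\Big).
\end{gathered}
\end{equation}
They are holomorphic for $t^{1/2}<|u|<t^{-1/2}$. We write $\varphi_i^\pm$ for
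the parts of $\varphi_i$ with positive and negative powers of $u$. Set
\begin{gather*}
M_+(u,w)=\frac{u}{w-u}+\frac{u}{u-tw},\qquad
M_-(u,w)=\frac{u}{w-u}-\frac{tu}{w-tu},\\
K_i(u,w)=z_i\,\rme^{\varphi_i^-(u)+\varphi_i^+(w)}M_+(u,w)
-\rme^{\chi_i(u)-\chi_i(w)}M_-(u,w),\\
V_i(u)=\frac{u^{-j_i}(\varepsilon^{-1}-u)^{N-r_i}(u-t/\varepsilon)^{r_i}}
{(u-\varepsilon)^{N-s_i}(1-tu/\varepsilon)^{s_i}},
\end{gather*}
and define operators on functions of one variable by
\begin{equation}\label{Gamma}
(\Gamma_if)(u)=f(u)-\frac{\rme^{\psi_i(u)}}{V_i(u)}
\res_{w=1/\varepsilon}\frac{K_i(u,w)V_i(w)\rme^{-\psi_i(w)}f(w)}{w}.
\end{equation}

\begin{theorem}\label{exact}
For all weights \eqref{weights},
\begin{equation}\label{exactf}
\Prob\big(h(p_1)=j_1,\dots,h(p_m)=j_m\big)=[z_1^{j_1}\cdots z_m^{j_m}]\;\E\,D,
\end{equation}
where the brackets extract a coefficient and
\[
D=\frac{\det_{0\le k,l<N}\big[\partial_u^k\,
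\Gamma_1\cdots\Gamma_m\,\partial_v^lM_+(u,v)\big]}
{\det_{0\le k,l<N}\big[\partial_u^k\partial_v^lM_+(u,v)\big]}
\bigg|_{u=\varepsilon,\ v=1/\varepsilon}.
\]
Here the operators act in the variable $u$.
\end{theorem}

\begin{remark}
For $m=1$ and $j_1=0$ this is a representation of the EFP, alternative to the
multiple integral of \cite{CP08}. The fields \eqref{fields} are a probabilistic
version of Korepin's dual fields \cite{K87,KBI}.
\end{remark}

\subsection{Main result: fluctuations of the inner curve}

Define
\begin{equation}\label{ABR}
\begin{gathered}
A(u)=\frac12+\frac{\varepsilon u}{1-\varepsilon u}
+\sum_{n\ge1}t^n\frac{(\varepsilon u)^{-n}-(\varepsilon u)^n}{1+t^n},\qquad
B(u)=A(1/u),\\
R(u)=\frac\omega2+\sum_{n\ge1}t^n\frac{\varepsilon^{-n}-\varepsilon^n}{1-t^{2n}}
(u^n+u^{-n}).
\end{gathered}
\end{equation}
A dot will denote $u\,\rmd/\rmd u$. For $u_0<0$ let $(\bar r,\bar s)$ be the
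point for which
\begin{equation}\label{curve}
\bar rA+\bar sB-R=\bar r\dot A+\bar s\dot B-\dot R=0\qquad\text{at }u=u_0.
\end{equation}
These points form the inner arctic curve. Poisson summation transforms
\eqref{curve} into the equation announced in \cite{Bu}; we do not use the
results of that note.

We fix the ratio $a/b$ and a compact interval $I\subset(-\infty,0)$. Large $c$
then means small $\varepsilon$, since $\varepsilon\sim b/c$,
$t\sim(a/b)^2\varepsilon^4$ and $\omega\to1/2$. For $u_0\in I$,
\begin{equation}\label{side}
\bar r=\frac{\omega}{1+u_0^2}+O(\varepsilon),\qquad
\bar s=\frac{\omega u_0^2}{1+u_0^2}+O(\varepsilon).
\end{equation}
As $c\to\infty$ the inner curve approaches the square with vertices at the
midpoints of the sides of the lattice. For large $I$ the points \eqref{side}
cover its north-west side, except for arbitrarily short ends. The other three
sides follow by reflections. We stress that $\varepsilon$ stays fixed as
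$N\to\infty$.

With all functions evaluated at $u_0$, put
\[
\varkappa^3=-\tfrac12\big(\bar r\ddot A+\bar s\ddot B-\ddot R\big)>0,\qquad
\Lambda=\varkappa N^{1/3},
\]
and introduce the scaled coordinates of a face,
\[
\tau(p)=\frac{(r-N\bar r)\dot A+(s-N\bar s)\dot B}{2\Lambda^2},\qquad
\xi(p)=\frac{(r-N\bar r)A+(s-N\bar s)B}{\Lambda}.
\]
Let $\mathcal A_1>\mathcal A_2>\cdots$ be the Airy line ensemble \cite{PS}. We
consider two kinds of sequences of faces $p=p(N)$, and attach a random variable
$\cN$ to each.
\begin{itemize}
\item For an \emph{edge sequence}, $(\tau(p),\xi(p))$ has a finite limit
$(\tau,\xi)$. We put $\cN=\#\{k:\mathcal A_k(\tau)-\tau^2>\xi\}$.
\item For a \emph{reference sequence}, $r=N\bar r+O(N^{2/3})$ and
$s/N\to\bar s+\frac12\min(\bar r,\bar s)$. These faces lie inside the curve, at
a distance of order $N$ from it. We put $\cN=0$.
\end{itemize}
Finally, let $L_N\in\Z+\frac12$ be independent of the Airy line ensemble, with
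\begin{equation}\label{LN}
\Prob(L_N=L)\propto t^{(L-N\omega)^2/2}.
\end{equation}

\begin{theorem}\label{airy}
For every $m$ there is $\varepsilon_0=\varepsilon_0(m,I,a/b)>0$ such that the
following holds for $\varepsilon<\varepsilon_0$ and $u_0\in I$. Let
$p_1,\dots,p_m$ be edge or reference sequences with
\begin{equation}\label{order}
s_{i+1}-s_i\to\infty,\qquad 0\le r_i-r_{i+1}\le2(s_{i+1}-s_i).
\end{equation}
Then, as $N\to\infty$,
\begin{equation}\label{main}
\sum_{H_1,\dots,H_m}\bigg|\Prob\big(H(p_i)=H_i\text{ for all }i\big)
-\E\prod_{i=1}^m\varpi(H_i-L_N+\cN_i)\bigg|\to0,
\end{equation}
where $H_i$ runs over $r_i+s_i+2\Z$. The function
$\varpi\colon\Z+\frac12\to[0,1]$, given by \eqref{varpi}, depends only on $t$.
Its sum over each of the two classes $\pm\frac12+2\Z$ equals one, and
$\varpi(\pm\frac12)\to1$ as $\varepsilon\to0$.
\end{theorem}

Thus the height is the level $L_N$ of the antiferroelectric region, minus the
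number $\cN$ of steps between the face and that region, plus a local thermal
noise. Any $m$ limits $(\tau_i,\xi_i)$ can be reached under the condition
\eqref{order}, by taking faces with equal $\tau_i$ in one column.

The noise can be removed by averaging. Let $w_N\to\infty$ be integers with
$w_N=o(N^{1/3})$. We say that the \emph{local level} $\mathcal L(p)$ equals
$d\in\Z+\frac12$ if more than three quarters of the faces $(r,s+k)$,
$0\le k<2w_N$, have heights $d\pm\frac12$. Exactly half of these heights are
even, so there is at most one such $d$.

\begin{theorem}\label{TW}
There is $\varepsilon_1=\varepsilon_1(I,a/b)>0$ such that the following holds
for $\varepsilon<\varepsilon_1$ and $u_0\in I$. Let $p$ be an edge sequence with
limit $(\tau,\xi)$, and let $p_*$ be a reference sequence in the same column.
Then both local levels exist with probability tending to one, and
$\mathcal L(p_*)-\mathcal L(p)$ converges in distribution to $\cN$. In
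particular,
\begin{equation}\label{TWf}
\lim_{N\to\infty}\Prob\big(\mathcal L(p)=\mathcal L(p_*)\big)=F_2(\xi+\tau^2),
\end{equation}
where $F_2$ is the GUE Tracy--Widom distribution \cite{TW}.
\end{theorem}

\begin{remark}
The probability in \eqref{TWf} is the counterpart of the EFP for the inner
curve. The idea of detecting steps through averaged heights comes from
\cite{BCJ}.
\end{remark}

\begin{remark}
For $a=b$ we have $\omega=1/2$. Then \eqref{LN} has one dominant value for odd
$N$, and two equally likely dominant values for even $N$. This agrees with the
parity effect seen in \cite{SZ}.
\end{remark}

Theorem~\ref{exact} is proved in Sect.~\ref{S2}. In Sect.~\ref{S3} we transform
the determinant, and in Sect.~\ref{S4} we prove Theorems~\ref{airy}
and~\ref{TW}.

\section{Heights and integrable structures}\label{S2}

In this section we express the constraint $h(p)=j$ by an operator which acts on
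the partition function through its spectral parameters. The strategy of applying
such operators in succession is that of Macdonald processes \cite{BC}. The
operator itself is related to the projections of \cite{EKP}; we give a direct
derivation.

\subsection{Projection onto a given height}

Attach a parameter $x_k$ to the $k$th row and $v_l$ to the $l$th column, with
the weights
\[
a=\sqrt t\,(v-x),\qquad b=x-tv,\qquad c=(1-t)\sqrt{xv}.
\]
The $x_k$ are distinct and close to $\varepsilon$, and the $v_l$ are distinct and
close to $1/\varepsilon$. Put
\[
G(x,y)=y-tx,\qquad f(x,y)=\frac{y-tx}{y-x},\qquad
\varDelta(x)=\prod_{k<l}(x_l-x_k).
\]
If an argument of $G$ or $f$ is a set, the product over its elements is meant.
The shuffle product of two symmetric functions is
\[
(F*F')(X)=\sum_{X=X'\sqcup X''}F(X')F'(X'')f(X',X'').
\]
It is associative and creates no poles at coinciding variables.

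We use two classical formulas. The first is Izergin's \cite{I}:
\begin{equation}\label{izergin}
Z=\mathrm{const}\cdot
\frac{\prod_{k,l}(v_l-x_k)(x_k-tv_l)}{\varDelta(x)\prod_k\sqrt{x_k}}
\det\big[M_+(x_k,v_l)\big].
\end{equation}
For the second, cut the lattice below the $s$th row, and let
$\lambda_1<\dots<\lambda_s$ be the columns across which $h(\cdot,s)$ increases.
The partition function of the upper part is the Bethe wave function
(see, e.g., \cite{IKR,BP}),
\begin{equation}\label{bethe}
\Psi_\lambda=\mathrm{const}\cdot\mathsf p_{\lambda_1}*\dots*\mathsf p_{\lambda_s},\qquad
\mathsf p_l(x)=\sqrt x\prod_{k<l}(v_k-x)\prod_{k>l}(x-tv_k).
\end{equation}
In both formulas the constant does not depend on the $x_k$.

Fix $p=(r,s)$, so that $h(p)=\#\{k:\lambda_k\le r\}$, and define
\begin{equation}\label{FPhi}
F_\lambda=\frac{\Psi_\lambda}
{\prod_{k\le s}\big[\sqrt{x_k}\prod_{l\le r}(v_l-x_k)\prod_{l>r}(x_k-tv_l)\big]},
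\qquad \Phi_\lambda=x_1\cdots x_s\,\varDelta(x)F_\lambda.
\end{equation}
Let $\langle x,y\rangle=\log(1-tx/y)$, extended bilinearly to formal linear
combinations of points. We identify a set with the formal sum of its points.

\begin{proposition}\label{proj}
For an antisymmetric function $\Phi$ of $X=(x_1,\dots,x_s)$ let
\begin{multline}\label{Pi}
(\Pi_j\Phi)(X)=\sum_{S,S'}(-1)^{|S'|}\oint
\prod_{k\in S}M_+(x_k,w_k)\prod_{k\in S'}M_-(x_k,w_k)\\
\times\rme^{\langle w_S,\mu\rangle-\langle\mu,x_S\rangle
-\langle\mu',\mu'\rangle+\langle\mu,X\rangle}\,\Phi(X')
\prod_{k\in S\cup S'}\Big(\frac{x_k}{w_k}\Big)^{j}\frac{\rmd w_k}{2\pi\rmi w_k}.
\end{multline}
The sum is over disjoint $S,S'\subset\{1,\dots,s\}$ with $|S|=j$, and
\[
\mu'=x_{S'}-w_{S'},\qquad \mu=x_S-w_S+\mu'.
\]
The list $X'$ is $X$ with $x_k$ replaced by $w_k$ for $k\in S\cup S'$. The
contour is a small clockwise circle which encloses the $v_l$ and none of the
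$x_k$. Then $\Pi_j\Phi_\lambda=\Phi_\lambda$ if $h(p)=j$, and
$\Pi_j\Phi_\lambda=0$ otherwise.
\end{proposition}

\begin{proof}
For two $n$-tuples $x$ and $w$ define
\[
e^\pm_w(x)=\frac{(-1)^{n(n-1)/2}\det[M_\pm(x_k,w_l)/x_k]}
{\varDelta(x)\varDelta(w)\prod_l(1-t)w_l}\,G^\pm,\qquad
G^+=G(w,x),\quad G^-=G(x,w).
\]
These are symmetric rational functions of $x$. In each $x_k$ they vanish at
infinity, and their only poles are simple poles at the $w_l$.

Below $J$, $K$, $L$ are subsets of $\{v_1,\dots,v_r\}$. Put
$n(J)=\prod f(v,v')$, over ordered pairs of distinct elements of $J$, and
\[
(\partial_JF)(X)=\frac{1}{n(J)f(J,X)}
\lim_{x_v\to v,\ v\in J}F\big((x_v)_{v\in J},X\big)\prod_{v\in J}(v-x_v).
\]
Expanding the determinants at a pole gives, for $K\subset J$ and $v\in J$,
\begin{equation}\label{rec}
\partial_Ke^+_J=f(J\setminus K,K)\,e^+_{J\setminus K},\qquad
\partial_ve^-_J=f(v,J\setminus v)\,\vartheta_v\,e^-_{J\setminus v},
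\end{equation}
where $\vartheta_v(X)=f(X,v)/f(v,X)$. We also have the Leibniz rule
\begin{equation}\label{leib}
\partial_v(F*F')=(\partial_vF)*F'+(\vartheta_vF)*(\partial_vF').
\end{equation}
It follows that
\begin{equation}\label{inverse}
\sum_{J=K\sqcup L}(-1)^{|K|}f(L,K)\,e^-_K*e^+_L=0,\qquad J\ne\varnothing.
\end{equation}
Indeed, by \eqref{rec} and \eqref{leib} the residues at $v$ of the terms
$(K\cup v,L)$ and $(K,L\cup v)$ cancel. The sum therefore has no poles, and it
vanishes at infinity.

Next, suppose that $h(p)=n$ for the given $\lambda$. By \eqref{bethe},
$F_\lambda=F^+*F^-$. Here $F^-$ has no poles near $1/\varepsilon$, and $F^+$ is a
function \eqref{FPhi} for the lattice with $n$ rows and the columns
$v_1,\dots,v_r$. There are $\binom rn$ such functions. By the Yang--Baxter
equation their span does not depend on the order of the columns. Put the columns
of a set $J$, $|J|=n$, last and take them for $\lambda$; by \eqref{izergin} this
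gives a multiple of $e_J^+$. The $e_J^+$ are linearly independent by
\eqref{rec}, so they form a basis of the span. Thus $F_\lambda$ is a linear
combination of functions $e^+_{J_0}*F^-$ with $|J_0|=n$.

Consider the operator
\begin{equation}\label{PiF}
F\mapsto\sum_{|J|=j}\sum_K(-1)^{|K|}\,e^+_J*e^-_K*\partial_K\partial_JF.
\end{equation}
For $F=e^+_{J_0}*F^-$ only $J\subset J_0$ contributes. By \eqref{rec} the sum
over $K$ is then \eqref{inverse} for the set $J_0\setminus J$. Hence
\eqref{PiF} preserves $F$ if $|J_0|=j$, and annihilates it otherwise.

It remains to rewrite \eqref{PiF}. Write $x=x_S$, $x'=x_{S'}$, $w=w_S$,
$w'=w_{S'}$, and let $X''$ be the rest of $X$. Then \eqref{PiF} equals
\[
\sum_{S,S'}\frac{(-1)^{|S'|}}{j!\,|S'|!}\oint
\frac{e^+_w(x)\,e^-_{w'}(x')\,f(x,x')f(x\cup x',X'')}
{n(w)\,n(w')\,f(w,w')f(w\cup w',X'')}\,F(X')\prod\frac{\rmd w_k}{2\pi\rmi}.
\]
Repeated residues at one $v_l$ do not occur, because $1/f$ vanishes on the
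diagonal. When we pass from $F$ to $\Phi$, all Vandermonde factors cancel. By
the antisymmetry of $\Phi$, each determinant can be replaced by its diagonal
term, which removes the factorials. We obtain \eqref{Pi} with the factor
\[
\frac{G(w,x)}{G(w,w)}\,\frac{G(x',w')}{G(w',w')}\,\frac{G(x,x')}{G(w,w')}\,
\frac{G(x\cup x',X'')}{G(w\cup w',X'')}
\]
in place of the exponential and the powers. The two agree by bilinearity, since
$G(x,y)=y\,\rme^{\langle x,y\rangle}$ and $X''=X-x-x'$.
\end{proof}

\subsection{The dual fields}\label{S22}

We now prove Theorem~\ref{exact}. As a function of $x_1,\dots,x_{s_i}$, the
partition function with the constraints at $p_{i+1},\dots,p_m$ is a linear
combination of the $\Psi_\lambda$. We may therefore impose the constraints one at
a time by Proposition~\ref{proj}, beginning with $p_m$. The circles are nested,
with that for $p_m$ innermost.

By \eqref{izergin} and \eqref{FPhi}, the $i$th operator acts on
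$\det[M_+(x_k,v_l)]$ as $\Pi_{j_i}$ conjugated by
$\prod_{k\le s_i}V_i^\circ(x_k)$, where
\[
V_i^\circ(u)=\frac{\prod_{l>r_i}(v_l-u)\prod_{l\le r_i}(u-tv_l)}
{\prod_{k>s_i}(u-x_k)}.
\]
In each term of the product of the $m$ operators, the argument $X$ of the $i$th
one is the formal sum $x_1+\dots+x_{s_i}-\sum_{l<i}\mu_l$. The factor
$\exp\langle\mu_i,x_1+\dots+x_{s_i}\rangle$ and the powers in \eqref{Pi} replace
$V_i^\circ$ by
\[
V_i(u)=u^{-j_i}V_i^\circ(u)\prod_{k\le s_i}(1-tu/x_k)^{-1}.
\]
Let $x^{(i)}$ and $w^{(i)}$ be the sets $x_S$ and $w_S$ of the $i$th operator.
The remaining exponent is
\begin{equation}\label{quad}
\sum_i\Big(\langle w^{(i)},\mu_i\rangle-\langle\mu_i,x^{(i)}\rangle
-\langle\mu_i',\mu_i'\rangle-\sum_{l<i}\langle\mu_i,\mu_l\rangle\Big).
\end{equation}

The only nonzero covariances of the fields \eqref{fields} are
\begin{gather*}
\E\,\varphi_i^+(x)\psi_i(y)=\langle x,y\rangle,\qquad
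\E\,\varphi_i^-(x)\psi_i(y)=-\langle y,x\rangle,\\
\E\,\chi_i(x)\chi_i(y)=-\langle x,y\rangle-\langle y,x\rangle,\qquad
\E\,\psi_i(x)\psi_l(y)=-\langle x,y\rangle\quad(l<i).
\end{gather*}
Hence the exponential of \eqref{quad} equals
\begin{equation}\label{lin}
\E\exp\sum_i\Big(\varphi_i^-(x^{(i)})+\varphi_i^+(w^{(i)})
+\chi_i(\mu_i')+\psi_i(\mu_i)\Big),
\end{equation}
where the fields are extended linearly to formal sums.

Under the expectation the variables are decoupled. Impose $|S|=j_i$ by
extracting the coefficient of $z_i^{j_i}$. The $i$th operator then applies
\eqref{Gamma}, with residues at all the $v_l$, to each of the first $s_i$ rows
of the determinant. We may apply it to the other rows too, because $1/V_i$
vanishes at $x_k$ for $k>s_i$. This gives \eqref{exactf} with
\[
D=\det\big[(\Gamma_1\cdots\Gamma_mM_+(\cdot,v_l))(x_k)\big]\big/
\det\big[M_+(x_k,v_l)\big].
\]

Finally, divide both determinants by $\varDelta(x)\varDelta(v)$ and let
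$x_k\to\varepsilon$, $v_l\to1/\varepsilon$, with the circles fixed. The
denominator has a nonzero limit, since $Z>0$. The numerator is bounded by a
constant times the exponential of a multiple of the supremum of the fields on a
compact set, which is integrable. The theorem follows by dominated convergence.

\section{Factorization of the determinant}\label{S3}

Near the inner curve the determinant $D$ involves a number of particles of order
$N$. In this section we extract their contribution exactly. What remains is a
determinant for the holes, which correspond to the steps.

From now on $\varepsilon$ is small and $u_0\in I$. We put
\[
k_N=\lfloor N\omega\rfloor,\quad \delta=N\omega-k_N,\quad
\varrho=\rme^4\max_{u\in I}|u|,\quad
\mathbb A=\{\varepsilon^{7/4}<|u|<\varepsilon^{-7/4}\}.
\]
Since $t$ is of order $\varepsilon^4$, the fields are holomorphic in $\mathbb A$.
The kernels $K_i$ are holomorphic in $\mathbb A\times\mathbb A$ off the diagonal.

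\subsection{The Izergin kernel}

Let $\cK$ be the span of the functions $\partial_v^lM_+(\cdot,v)$, $0\le l<N$, at
$v=1/\varepsilon$. Let $\cI f$ be the element of $\cK$ with
$\cI f-f=O((u-\varepsilon)^N)$. Then $D$ is the determinant of
$\cI\,\Gamma_1\cdots\Gamma_m$ on $\cK$. We compute $\cI$ by comparison with an
elliptic kernel. A comparison with a solvable reference weight is also used in
\cite{LZ}.

Put $\theta(u)=\prod_{n\ge0}(1-t^nu)(1-t^{n+1}/u)$ and
\[
E(u)=u^{-k_N}\bigg(\frac{\theta(u/\varepsilon)}{\theta(\varepsilon u)}\bigg)^N,
\qquad
S_\delta(u)=\sum_{n\in\Z}\frac{t^{n+\delta}u^n}{1+t^{n+\delta}}\quad(1<|u|<1/t).
\]
The function $S_\delta$ extends meromorphically to $\mathbb C\setminus\{0\}$,
with simple poles on $t^{\Z}$ and residue $1$ at $u=1$. We have
$S_\delta(tu)=-t^{-\delta}S_\delta(u)$ and $E(tu)=t^\delta E(u)$.

\begin{lemma}\label{kernel}
We have $\cI=E\,\mathcal S\,E^{-1}$, where
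\[
(\mathcal Sg)(u)=\oint S(u,w)g(w)\frac{\rmd w}{2\pi\rmi w}
\]
over a small counter-clockwise circle around $\varepsilon$ not enclosing $u$.
The difference $S(u,w)-S_\delta(u/w)$ is holomorphic for $u,w\in\mathbb A$,
$|w|<\varrho$, and tends to zero locally uniformly as $N\to\infty$.
\end{lemma}

\begin{proof}
Define $\cI_0$ by the same formulas with the kernel $S_\delta(u/w)$. Let $\cK_0$
be the space of meromorphic functions with $f(tu)=-f(u)$ whose only poles lie on
$t^\Z/\varepsilon$ and have order at most $N$. Then $\cI_0f\in\cK_0$ and
$\cI_0f-f=O((u-\varepsilon)^N)$.

If $f\in\cK_0$ vanishes to order $N$ at $\varepsilon$, then $f/E$ is holomorphic
in $\mathbb C\setminus\{0\}$ and is multiplied by a negative number under
$u\mapsto tu$. Its Laurent series must then vanish. Thus $\cI_0$ is a projection
onto $\cK_0$.

Let $\mathsf k$ be the operator $u^n\mapsto t^{|n|}u^n/(1+t^{|n|})$ on functions
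on the circle $|u|=\varrho$. Its values are holomorphic for
$t\varrho<|u|<\varrho/t$. Comparing Laurent coefficients, we find
$(1-\mathsf k)M_+(\cdot,v)=-S_0(\cdot/v)$, so $(1-\mathsf k)\cK\subset\cK_0$. For
$F=\cI f$ we have $\cI_0F=\cI_0f$, and therefore
\begin{equation}\label{Feq}
F=\cI_0f+(1-\cI_0)\mathsf kF.
\end{equation}

Let $\Omega=\{t\varepsilon^{-7/4}<|u|<\varepsilon^{-7/4}\}\supset\mathbb A$. For
$g$ holomorphic on $\overline\Omega$ and $u\in\Omega$, the residue theorem gives
\[
(1-\cI_0)g(u)=-E(u)\oint_{\partial\Omega}S_\delta(u/w)\frac{g(w)}{E(w)}
\frac{\rmd w}{2\pi\rmi w}.
\]
For large $N$, $|E|^{1/N}$ is of order $\varepsilon^{-1}$ on $|u|=\varrho$. On
$\partial\Omega$ it is of order $\varepsilon^{-2+7\omega/4}$, which is much
larger because $\omega$ is close to $1/2$. Hence $\mathsf k(1-\cI_0)$ is
exponentially small in $N$ in the supremum norm on $\Omega$. Solving
\eqref{Feq}, we get
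\[
\cI-\cI_0=(1-\cI_0)\big(1-\mathsf k(1-\cI_0)\big)^{-1}\mathsf k\,\cI_0 .
\]
Thus $S-S_\delta$ is holomorphic in the stated domain. On compact subsets it is
$O(\max_{|u|=\varrho}|E|/\min_{\partial\Omega}|E|)$.
\end{proof}

\subsection{Dressing}

In $\mathbb A$ the function $V_iE$ has one zero, of order $s_i$ at
$\varepsilon$, and one pole, of order $r_i$ at $1/\varepsilon$. Between them we
can write
\[
V_iE=\mathrm{const}\cdot u^{\ell_i}\exp\sum_{n\ne0}(1+t^{|n|})U_{i,n}u^n,\qquad
\ell_i=r_i+s_i-j_i-k_N.
\]
This defines the numbers $U_{i,n}=O(N\varepsilon^{|n|})$. Put
\[
\psi_i^*(u)=\sum_{n\ne0}t^{|n|}U_{i,n}u^n,\qquad
U_i=\mathrm{const}\cdot V_iE\,\rme^{-\psi_i^*},\qquad U_i(u_0)=1.
\]
Expanding the logarithms of the factors of $V_i$ and $E$ gives
\begin{equation}\label{Udot}
\dot U_i/U_i=r_iA+s_iB-NR+\tfrac12(H_i+N\omega)-k_N,\qquad H_i=r_i+s_i-2j_i.
\end{equation}
The division of the coefficients by $1+t^{|n|}$ is the dressing familiar from the
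Bethe ansatz; compare \cite{KBI,KKMST}.

Let $\varphi_{i,n}$ and $\psi_{i,n}$ be the coefficients of $u^n$ in the fields,
so that $\E\,\varphi_{i,-n}\psi_{i,n}=t^{|n|}/n$. Inserting the factor
$\exp(-\sum_nnU_{i,n}\varphi_{i,-n})$ under the expectation in \eqref{lin}
multiplies the result by $\exp(-\psi_i^*(\mu_i))$. This is compensated by the
replacement of $\psi_i$ with $\psi_i+\psi_i^*$. The argument of Sect.~\ref{S22}
and Lemma~\ref{kernel} now give
\begin{equation}\label{dressed}
\Prob\big(H(p_i)=H_i\text{ for all }i\big)
=[z_1^{j_1}\cdots z_m^{j_m}]\;\E\Big[\tilde D\,
\rme^{-\sum_{i,n}nU_{i,n}\varphi_{i,-n}}\Big].
\end{equation}
Here
\begin{equation}\label{Dtilde}
\tilde D=\det\big(1+\mathcal S(\tilde\Gamma_1\cdots\tilde\Gamma_m-1)\big),
\end{equation}
and $\tilde\Gamma_i$ is \eqref{Gamma} with $V_i\rme^{-\psi_i}$ replaced by
\[
W_i=U_i\rme^{-\psi_i}.
\]
If $g$ is holomorphic at $1/\varepsilon$, then $(\tilde\Gamma_i-1)g$ is
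meromorphic in $\mathbb A$, and its only pole is at $\varepsilon$, of order at
most $s_i$. The operator added to $1$ in \eqref{Dtilde} thus has its range in the
$N$-dimensional space $E^{-1}\cK$.

\subsection{From particles to holes}

Let $T$ be the circle $|u|=|u_0|$. Let $T_0$ be the circle of radius
$\varepsilon^{3/2}$, and let $T_i$, $1\le i\le m$, be that of radius
$2^{-i}\varepsilon^{-3/2}$. All are centred at the origin and oriented
counter-clockwise. For a kernel $K$ and a circle $C$ write
\[
(K^Cf)(u)=\oint_CK(u,w)f(w)\frac{\rmd w}{2\pi\rmi w}.
\]
By Cauchy's theorem,
\begin{equation}\label{circles}
\tilde\Gamma_i=1+W_i^{-1}\big(K_i^T-K_i^{T_i}\big)W_i,\qquad
\mathcal S=S^T-S^{T_0},
\end{equation}
at the points which do not lie between the two circles involved.

Let $P$ and $Q=1-P$ be the projections of $L^2(T)$ onto the powers $u^n$ with
$n\ge1$ and $n\le0$. Put
\[
\beta_i=z_i\rme^{\varphi_i},\qquad \beta_{li}=\beta_l\cdots\beta_i,\qquad
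\beta=\beta_{1m},\qquad |z_i|=1.
\]
The boundary values on $T$ from inside and from outside are
\begin{equation}\label{plemelj}
\begin{aligned}
(K_i^T)^\ins&=P(\beta_i-1)+\mathsf R_i,&
(K_i^T)^\out&=Q(1-\beta_i)+\mathsf R_i,\\
(S^T)^\ins&=-P+\mathsf R_0,& (S^T)^\out&=Q+\mathsf R_0,
\end{aligned}
\end{equation}
where the operators $\mathsf R_i$ have holomorphic kernels.

We replace \eqref{Dtilde} by a linear system. For $g_0,\dots,g_m\in L^2(T)$ and
$f_i\in L^2(T_i)$, $0\le i\le m$, put
\[
Y_0=S^T(g_m-g_0)+S^{T_0}f_0,\qquad Y_i=K_i^T(W_ig_i)-K_i^{T_i}f_i\quad(i\ge1).
\]
Let $\bA$ be the operator which maps $(g,f)$ to the functions
\begin{align}
&g_m-Y_0^\out&&\text{on }T,\label{A0}\\
&W_i(g_{i-1}-g_i)-Y_i^\ins&&\text{on }T,\label{Ai}\\
&f_0-\textstyle\sum_{l\ge1}W_l^{-1}Y_l&&\text{on }T_0,\label{F0}\\
&f_i-W_iY_0-\textstyle\sum_{l>i}W_iW_l^{-1}Y_l&&\text{on }T_i,\label{Fi}
\end{align}
where $1\le i\le m$. The passage to holes is the change of variables
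\begin{equation}\label{change}
y_0=g_0,\quad y_i=W_i(g_{i-1}-\beta_ig_i);\qquad
g_i=\beta_{1i}^{-1}y_0-\sum_{l=1}^i\beta_{li}^{-1}W_l^{-1}y_l.
\end{equation}
By \eqref{plemelj}, it turns \eqref{A0} and \eqref{Ai} into
\begin{equation}\label{crossed}
y_0-Y_0^\ins,\qquad y_i-Y_i^\out.
\end{equation}
The two sides of $T$ have been exchanged.

Let $\cH_\ins$ and $\cH_\out$ be the Hardy spaces of the annuli
$\rme^{-3}<|u/u_0|<1$ and $1<|u/u_0|<\rme^3$. We choose the norms in which the
powers $(u/u_0)^n$ are orthogonal and have length equal to their supremum on the
annulus. By \eqref{crossed}, in the variables $(y,f)$ the operator $\bA-1$ takes
its values in
\[
\cH=\cH_\ins\oplus\cH_\out^{\oplus m}\oplus\bigoplus_{i=0}^mL^2(T_i).
\]
On the subspace $\cH_0=PL^2(T)\oplus(QL^2(T))^{\oplus m}$ define
\begin{equation}\label{BH}
\begin{aligned}
(\bB y)_0&=P\beta^{-1}y_0,&
(\bB y)_i&=Q\beta_i^{-1}y_i+\sum_{l=1}^{i-1}
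Q\frac{(1-\beta_i)W_i}{\beta_{li}W_l}\,y_l,\\
(\bH y)_0&=-\sum_{l=1}^mP\frac{y_l}{\beta_{lm}W_l},&
(\bH y)_i&=-Q\frac{(1-\beta_i)W_i}{\beta_{1i}}\,y_0.
\end{aligned}
\end{equation}
On the orthogonal complement of $\cH_0$ put $\bB=1$ and $\bH=0$. The operator
$\bB$ is triangular. Its diagonal blocks are Toeplitz operators, which are
inverted by the Wiener--Hopf factorization
$\rme^{\varphi}=\rme^{\varphi^-}\rme^{\varphi^+}$.

\begin{proposition}\label{factor}
We have
\[
\tilde D=\Sigma\cdot\det\nolimits_{\cH}(\bB^{-1}\bA)\prod_{i=1}^m
z_i^{\ell_i}\,\rme^{\sum_nn(U_{i,n}-\psi_{i,n})\varphi_{i,-n}},
\]
where $\Sigma=\det\big[(Q+P\beta^{-1})(Q+P\beta_1)\cdots(Q+P\beta_m)\big]$.
\end{proposition}

\begin{proof}
We use repeatedly that the commutator of $P$ with an analytic function is of
trace class. The argument is in the spirit of the proof of the
Borodin--Okounkov identity in \cite{BW}.

\emph{Step 1.} The rows \eqref{Ai} and \eqref{F0} are triangular in the unknowns
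$g_{m-1},\dots,g_0,f_0$, with invertible diagonal. Eliminate these unknowns, and
let $X$ be the Schur complement, acting on $(g_m,f_1,\dots,f_m)$. We claim that
$\det X=\tilde D$.

Write $X=X_1+\iota\mathcal Y$, where $X_1$ is obtained by omitting $Y_0$. The
operator $\mathcal Y$ maps the unknowns to $-Y_0$, regarded as an element of the
Hardy space of $|u_0|<|u|<\varepsilon^{-3/2}$, and
\[
\iota g=(g|_T,W_1g|_{T_1},\dots,W_mg|_{T_m}).
\]
The operator $X_1-1$ is strictly triangular and of trace class. The operator
$\mathcal Y$ is of trace class by \eqref{plemelj}, because
$g_0-g_m=\sum_lW_l^{-1}Y_l^\ins$ and $QW_l^{-1}P$ is of trace class. Hence
$\det X=\det(1+\mathcal YX_1^{-1}\iota)$.

For the unknowns $X_1^{-1}\iota g$, downward induction in $i$ and
\eqref{circles} show that $g_i$ and $f_i/W_i$ are the restrictions of
$\tilde\Gamma_{i+1}\cdots\tilde\Gamma_mg$ to $T$ and $T_i$. Then $g_0-g_m$ and
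$f_0$ are the restrictions of $(\tilde\Gamma_1\cdots\tilde\Gamma_m-1)g$ to $T$
and $T_0$. So
$\mathcal YX_1^{-1}\iota=\mathcal S(\tilde\Gamma_1\cdots\tilde\Gamma_m-1)$, as
claimed.

\emph{Step 2.} Let $\bA'$ be the identity on the $f_i$, with the other rows
\[
(Q+P\beta^{-1})y_0-\sum_{l\ge1}P\beta_{lm}^{-1}W_l^{-1}Py_l,\qquad
y_i-Q(1-\beta_i)W_ig_i.
\]
By \eqref{plemelj} and \eqref{crossed}, $\bA-\bA'$ is of trace class. The $i$th
row of $\bA'$ equals $W_ig_{i-1}-(Q+P\beta_i)W_ig_i$, and its vanishing implies
$Py_i=0$. The same elimination as in Step~1 therefore gives the identity on
$f_1,\dots,f_m$, and on $g_m$ the invertible operator
\[
X'=(Q+P\beta^{-1})\prod_{i=1}^mW_i^{-1}(Q+P\beta_i)W_i.
\]
The eliminated blocks of $\bA$ and $\bA'$ are triangular with the same diagonal.
It follows that $\tilde D=\det X'\cdot\det(\bA'^{-1}\bA)$.

The operator $\bA'-1$ has its range in $\cH_0$, so $\bA'^{-1}\bA-1$ has its range
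in $\cH$. It is of trace class on $\cH$ as well, and the determinant may be
computed there. On $\cH_0$ the operator $\bA'$ is triangular with the same
diagonal as $\bB$. Hence $\det_\cH(\bB^{-1}\bA')=1$, and
$\det(\bA'^{-1}\bA)=\det_\cH(\bB^{-1}\bA)$.

\emph{Step 3.} We have
\[
\det X'=\Sigma\prod_i\det\big[(Q+P\beta_i)^{-1}W_i^{-1}(Q+P\beta_i)W_i\big].
\]
Put $O=P(\log\beta_i)P$. Then $Q+P\beta_i=\rme^O(1+O')$ with $O'$ of trace class,
and the factor $1+O'$ cancels from the $i$th determinant. That determinant is
thus $\exp\Tr(W_i^{-1}OW_i-O)$. The kernel of $W_i^{-1}PW_i-P$ is analytic and
equals $\dot W_i/W_i$ on the diagonal. Therefore the trace is
\[
\oint_T\log\beta_i\,\frac{\dot W_i}{W_i}\frac{\rmd u}{2\pi\rmi u}
=\ell_i\log z_i+\sum_nn(U_{i,n}-\psi_{i,n})\varphi_{i,-n}.\qedhere
\]
\end{proof}

The terms of order $N$ in the exponent now cancel against those in
\eqref{dressed}. Since $j_i-\ell_i=k_N-H_i$, we arrive at
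\begin{multline}\label{final}
\Prob\big(H(p_i)=H_i\text{ for all }i\big)\\
=\Big[\prod_iz_i^{k_N-H_i}\Big]\;
\E\Big[\Sigma\,\rme^{-\sum_{i,n}n\psi_{i,n}\varphi_{i,-n}}\det(\bB^{-1}\bA)\Big].
\end{multline}
The coefficient is extracted by integration over $|z_i|=1$.

\section{Asymptotics in the thermodynamic limit}\label{S4}

We first find the limit of the determinant in \eqref{final} for fixed fields,
with a bound which can be integrated. We then compute the Gaussian average, and
finally remove the thermal noise.

It is enough to argue along subsequences on which $\delta$ has a limit
$\delta_\infty$ and the parities of $r_i+s_i-k_N$ are constant. We fix the
integers $H_i-k_N$, so that the last two terms in \eqref{Udot} have a bounded
sum.

Two kinds of constants will appear. The letter $C$ denotes constants which depend
only on $m$, $I$ and $a/b$, and \emph{not on} $\varepsilon$. The constants $C_1$
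may depend on anything except $N$, the $z_i$ and the fields.

\subsection{Saddle-point estimates}

Write $u=u_0\rme^\lambda$ with $|\operatorname{Im}\lambda|\le\pi$. For
$\Lambda^{-1}\le\sigma_0\le1$ consider the closed contours
\[
\mathcal C_\mp(\sigma_0)\colon\quad\lambda=\mp\sigma+\rmi\theta,\qquad
\sigma=\sigma_0+|\theta|/10,\quad|\theta|\le\pi.
\]

\begin{lemma}\label{saddle}
For small $\varepsilon$ and large $N$ the following statements hold.
\begin{enumerate}
\item[(a)] On $\mathcal C_\mp(\sigma_0)$ we have
$|U_i^{\pm1}|\le C_1\exp(C\Lambda^3\sigma_0^3-\Lambda^3|\theta|^3/C)$. For a
reference sequence the bound has an additional factor $\rme^{-N\sigma/C}$.
\item[(b)] For an edge sequence, $U_i(u_0\rme^{\zeta/\Lambda})$ tends to
$\hat U_i(\zeta)=\rme^{-\zeta^3/3+\tau_i\zeta^2+\xi_i\zeta}$.
\item[(c)] For $l<i$ and $\lambda=\rmi\theta$ we have
$|U_i/U_l|\le\exp(-\varepsilon(s_i-s_l)\theta^2/C)$.
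\item[(d)] The functions $U_i^{-1}$ on $T_0$, $U_i$ on $T_i$, and $U_i/U_l$ on
$T_i$ for $l>i$, all tend to zero uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde A$, $\tilde B$, $\tilde R$ be the primitives of $A$, $B$, $R$ in
$\lambda$ which vanish at $\lambda=0$. Put
$\mathsf G=\bar r\tilde A+\bar s\tilde B-\tilde R$. For
$|\operatorname{Re}\lambda|\le3$, formulas \eqref{ABR} give
\begin{equation}\label{small}
A=\tfrac12+\varepsilon u+O(\varepsilon^2),\quad
B=\tfrac12+\varepsilon/u+O(\varepsilon^2),\quad
R=\tfrac\omega2+O(\varepsilon^3).
\end{equation}
By \eqref{curve}, $\mathsf G$ has a triple zero at $\lambda=0$. By \eqref{side},
$\mathsf G'''=2\varepsilon\bar ru_0\cosh\lambda+O(\varepsilon^2)$. Hence
\[
N\mathsf G=\Lambda^3\big(2(\lambda-\sinh\lambda)+O(\varepsilon|\lambda|^3)\big).
\]
For an edge sequence, \eqref{Udot} gives
\[
\log U_i=N\mathsf G+\xi(p_i)\Lambda\lambda+\tau(p_i)\Lambda^2\lambda^2
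+O\big(|\lambda|+N^{2/3}|\lambda|^3\big).
\]
Since $\mathsf G'''(0)=-2\varkappa^3$, this proves (b). It also proves (a),
because on the contours
\[
\mp\operatorname{Re}(\lambda-\sinh\lambda)=\sigma-\sinh\sigma\cos\theta
\ge\frac{2\sigma\theta^2}{\pi^2}-\frac{\sigma^3}{5}
\ge\frac{|\theta|^3}{60}-\sigma_0^3.
\]
For a reference sequence, $\log U_i$ is an expression of the same form plus
$N\eta\tilde B$, where $\eta\to\frac12\min(\bar r,\bar s)$. By \eqref{small},
$\pm\operatorname{Re}\tilde B\le-\sigma/4$ on $\mathcal C_\mp$, which gives the
additional factor.

On $T$ we have
\begin{align*}
\operatorname{Re}\tilde A&=\varepsilon|u_0|(1-\cos\theta)+O(\varepsilon^2\theta^2),\\
\operatorname{Re}\tilde B&=-\varepsilon|u_0|^{-1}(1-\cos\theta)+O(\varepsilon^2\theta^2).
\end{align*}
Together with \eqref{order} this proves (c).

Finally, on $\mathbb A$ the moduli of $\rme^{\tilde A}$, $\rme^{\tilde B}$,
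$\rme^{\tilde R}$ agree, up to factors $C^{\pm1}$, with those of
\[
u^{1/2}/(1-\varepsilon u),\qquad u^{1/2}(1-\varepsilon/u),\qquad u^{\omega/2}.
\]
Put $\eta=0$ for edge sequences, and recall that
$\bar r+\bar s=\omega+O(\varepsilon)$. The three functions in (d) are then
bounded by $C_1$ times
\[
\big(C\varepsilon^{\bar r/2-3\eta/4}\big)^N,\qquad
\big(C\varepsilon^{\bar s/2-\eta/4}\big)^N,\qquad
\big(C\varepsilon^{1/4}\big)^{s_l-s_i},
\]
for $U_i$, $U_i^{-1}$ and $U_i/U_l$, respectively. The last bound uses
\eqref{order}. All the exponents of $\varepsilon$ are positive.
\end{proof}

\subsection{The limit for fixed fields}

Let $\rho$ be the sum, over all the terms of all the series \eqref{fields}, of
their suprema on $\mathbb A$. Call an operator \emph{admissible} if its singular
values satisfy
\[
\mathsf s_k\le C_1\rme^{C\rho-k/C},\qquad k\ge1.
\]
A sum of at most $C$ admissible operators is admissible. So is the product of an
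admissible operator with one of norm at most $C_1\rme^{C\rho}$. For admissible
$O$,
\begin{equation}\label{weyl}
|\det(1+O)|\le\prod_k(1+\mathsf s_k)\le C_1\rme^{C\rho^2}.
\end{equation}
The restriction of a Hardy space to a circle at a fixed logarithmic distance
from the boundary of its annulus is admissible. Hence so are the operators
$\mathsf R_i$ and $[P,\beta_i]$, and $|\Sigma|\le C_1\rme^{C\rho^2}$. By
Lemma~\ref{saddle}(c), $\|\bB^{-1}\|\le C\rme^{C\rho}$.

\begin{lemma}\label{blocks}
We have $\bA=\bB+\bH+\bD+\bE$, where $\bH$, $\bD$ and $\bE$ are admissible. For
fixed fields and $z_i$, the operator $\bE$ tends to zero in trace norm, and $\bD$
does not depend on $N$. The only nonzero blocks of $\bD$ map $y_i$ to $y_i$ and
$f_i$ to $y_i$, $0\le i\le m$.
\end{lemma}

\begin{proof}
We examine the blocks of \eqref{crossed}, \eqref{F0} and \eqref{Fi}, with the
$g_i$ given by \eqref{change}.

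\emph{From $y_0$ to $y_i$, $i\ge1$.} Since $y_0\in\cH_\ins$, we can deform $T$
to $\mathcal C_-(\sigma_0)$. The block becomes an integral of rank-one operators,
\begin{equation}\label{bochner}
y_0\mapsto-\oint_{\mathcal C_-(\sigma_0)}K_i(\cdot,w)\,
\frac{W_i(w)}{\beta_{1i}(w)}\,y_0(w)\,\frac{\rmd w}{2\pi\rmi w}.
\end{equation}
The vector $K_i(\cdot,w)\in\cH_\out$ and the functional $y_0\mapsto y_0(w)$ have
norms at most $C_1\rme^{C\rho}\sigma^{-1/2}$. The corresponding block of $\bH$ is
given by the same integral, with a vector and a functional which differ from
these by at most $C_1\rme^{C\rho}$ in norm. Take $\sigma_0=1/\Lambda$. By
Lemma~\ref{saddle}(a), both blocks have trace norm at most $C_1\rme^{C\rho}$, and
that of their difference is $O(\Lambda^{-1/2})$.

To prove admissibility, take $\sigma_0=J^{1/3}/\Lambda$ with
$1\le J\le\Lambda^3$. Fix a large constant $C'\ge\pi$, independent of
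$\varepsilon$. The part $|\theta|>C'\sigma_0$ of \eqref{bochner} has trace norm
at most $C_1\rme^{C\rho-J}$, and it is empty if $J=\Lambda^3$.

Cover the rest of the contour by at most $C$ discs of radius $\sigma_0/4$ in the
variable $\lambda$, centred on the contour. In each disc replace the functional
$y_0\mapsto y_0(w)$ by its Taylor polynomial of degree $k$. This gives an
operator of rank at most $Ck$. By Cauchy's estimate the error has norm at most
$C_1\rme^{C\rho+CJ}2^{-k}$. The choice $J=\min(k/C'',\Lambda^3)$, with $C''$
large, proves that the block is admissible. The same proof applies to the block
of $\bH$.

\emph{From $y_l$ to $y_0$, $l\ge1$.} The argument is the same, with
$\mathcal C_+$, $W_l^{-1}$ and $S$.

\emph{From $y_l$ to $y_i$, $l,i\ge1$, $l\ne i$.} The block vanishes for $l>i$.
For $l<i$ it is $(K_i^T)^\out\beta_{li}^{-1}W_iW_l^{-1}$. It differs from the
block of $\bB$ by two terms. One contains $\mathsf R_i$. The other contains the
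restriction to $T$ of the positive powers in $\cH_\out$. Both terms are
admissible. They tend to zero in trace norm, because $W_i/W_l\to0$ boundedly
almost everywhere on $T$, by Lemma~\ref{saddle}(c).

\emph{From $y_i$ and from $f_i$ to $y_i$.} These blocks contain no $W$. By
\eqref{plemelj} they differ from those of $\bB$ by admissible operators. They
depend on $N$ only through $S$, so by Lemma~\ref{kernel} the differences
converge in trace norm. Their limits define $\bD$.

\emph{The rows \eqref{F0} and \eqref{Fi}.} Each function $Y_l$ in these rows is
holomorphic in an annulus of fixed logarithmic width around the circle on which
it is evaluated. After the contour deformations made above, it is bounded there
by $C_1\rme^{C\rho}\|(y,f)\|$. Its restriction to the circle is therefore given
by an admissible operator. By Lemma~\ref{saddle}(d), these rows differ from the
identity by admissible operators which tend to zero in trace norm.
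\end{proof}

The operator $\bB+\bD$ is block triangular. Hence
$\det(1+\bB^{-1}\bD)=d_0d_1\cdots d_m$, where
\begin{equation}\label{di}
\begin{aligned}
d_0&=\det\big[(Q+P\beta^{-1}P)^{-1}\big(\mathsf S+(1-\mathsf S)\beta^{-1}\big)\big],\\
d_i&=\det\big[(P+Q\beta_i^{-1}Q)^{-1}\big(1+(K_i^T)^\ins\big)\beta_i^{-1}\big].
\end{aligned}
\end{equation}
Here $\mathsf Su^n=t^{n+\delta_\infty}u^n/(1+t^{n+\delta_\infty})$, and the
determinants may be computed on $L^2(T)$. They do not involve the fields
$\psi_i$. Put
\[
\mathcal F(z_1,\dots,z_m)=\E\prod_iz_i^{\cN_i},
\]
where the expectation refers to the Airy line ensemble. This is an entire
function.

\begin{proposition}\label{limit}
We have $|\det(\bB^{-1}\bA)|\le C_1\rme^{C\rho^2}$. For fixed fields and $z_i$,
\[
\det(\bB^{-1}\bA)\to d_0d_1\cdots d_m\,
\mathcal F\big(\beta_1(u_0),\dots,\beta_m(u_0)\big).
\]
\end{proposition}

\begin{proof}
The bound follows from Lemma~\ref{blocks} and \eqref{weyl}. In computing the
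limit we may omit $\bE$.

Let $\mathcal J\colon L^2(T)\to L^2(\rmi\mathbb R)$ be the isometry given by
the substitution $u=u_0\rme^{\zeta/\Lambda}$, applied to each component of
$\cH_0$. Consider the limits of $\mathcal JO\mathcal J^*$ for the operators $O$
in \eqref{BH}. The projections $P$ and $Q$ converge strongly to the projections
onto the exponentials $\rme^{\nu\zeta}$ with $\nu>0$ and $\nu<0$, which we denote
by the same letters. A fixed continuous function converges strongly to its value
at $u_0$. For edge sequences and $l<i$, the ratio $U_i/U_l$ converges strongly to
$\hat U_i/\hat U_l$, by Lemma~\ref{saddle}(b,c).

The blocks of $\bH$ converge in trace norm. This follows by dominated convergence
in the integrals of the form \eqref{bochner} with $\sigma_0=1/\Lambda$. For
reference sequences these blocks tend to zero. By \eqref{order} the reference
sequences come last, so they drop out of $\bB^{-1}\bH$. We conclude that
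$\mathcal J\bB^{-1}\bH\mathcal J^*$ converges in trace norm.

The operator $\bD$ is fixed and compact, and $\mathcal J^*\to0$ weakly. Hence
$\bD\mathcal J^*\to0$ strongly, and $\bD\bB^{-1}\bH\to0$ in trace norm. It follows
that
\[
\det(\bB^{-1}\bA)=\det(1+\bB^{-1}\bD)\det(1+\bB^{-1}\bH)+o(1).
\]

In the limit the $\beta_i$ are constants. Multiply $y_l$ by
$\beta_1\cdots\beta_{l-1}\rme^{\psi_l(u_0)}$, and normalize the diagonal blocks to
the identity. The limit of $\bB+\bH$ then has the rows
\[
y_0-\sum_{l\ge1}P\hat U_l^{-1}y_l,\qquad
y_i-(1-\beta_i)\Big(Q\hat U_iy_0-\sum_{1\le l<i}Q\hat U_i\hat U_l^{-1}y_l\Big).
\]
Here $Q\hat U_iP$ and $P\hat U_l^{-1}Q$ are defined by integration over the
limiting contours, which lie to the left and to the right of $\rmi\mathbb R$.

Eliminate $y_0$, and expand $y_i$ in the exponentials $\rme^{(\xi_i-x)\zeta}$,
$x>\xi_i$. We obtain the determinant of $1-[(1-\beta_i)\mathsf K_{il}]$ on
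$\bigoplus_iL^2(\xi_i,\infty)$, where
\begin{multline*}
\mathsf K_{il}(x,x')=\iint
\frac{\rme^{-\zeta^3/3+\tau_i\zeta^2+x\zeta}}
{\rme^{-\zeta'^3/3+\tau_l\zeta'^2+x'\zeta'}}
\frac{\rmd\zeta\,\rmd\zeta'}{(2\pi\rmi)^2(\zeta'-\zeta)}\\
-\mathbf 1_{l<i}\,\frac{\rme^{-(x-x')^2/4(\tau_i-\tau_l)}}{\sqrt{4\pi(\tau_i-\tau_l)}}.
\end{multline*}
The determinant is taken relative to the unipotent operator formed by the second
terms. Up to conjugation and transposition, $\mathsf K$ is the extended Airy
kernel in the coordinates of the lines $\mathcal A_k(\tau)-\tau^2$. The
determinant is therefore $\mathcal F(\beta_1,\dots,\beta_m)$ \cite{PS,J,BCR}. If
$\tau_i=\tau_l$, the heat kernel is a delta function. It multiplies the two
weights attached to that time, as the definition of $\mathcal F$ requires.
\end{proof}

\subsection{The Gaussian average}

A term of \eqref{fields} with the index $n$ and the Gaussian coefficient $\gamma$
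is bounded on $\mathbb A$ by $(C\varepsilon^{1/4})^{|n|}|\gamma|$. The
Cauchy--Schwarz inequality gives
\[
\rho^2\le C\varepsilon^{1/4}\sum(C\varepsilon^{1/4})^{|n|}|\gamma|^2,
\]
with at most $C$ terms for each $n$. The integrand of \eqref{final} is at most
$C_1\rme^{C\rho^2}$, where $C$ does not depend on $\varepsilon$. For small
$\varepsilon$ this bound is integrable. We may therefore substitute the limit of
Proposition~\ref{limit} into \eqref{final}.

After this substitution, the variables $\bar\gamma_{i,n}$ occur only in the
exponent
\[
-\sum_{i,n}n\psi_{i,n}\varphi_{i,-n}
=-\sum_{i,n}t^{|n|}|\gamma_{i,n}|^2+(\text{terms linear in the }\gamma_{i,n}).
\]
Everything except the first sum on the right is an entire function of the
$\gamma_{i,n}$. Multiply all the $\gamma_{i,n}$ by a common phase and average over
it. This preserves their law and the first sum, and it sets $\varphi_i=0$
everywhere else. The first sum then contributes $\prod_{n\ge1}(1+t^n)^{-2}$ for
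each $i$.

At $\varphi=0$ we have $\Sigma=1$ and $\beta_i=z_i$. The operator in $d_0$ is
diagonal. With $\beta=z_1\cdots z_m$, Jacobi's triple product gives
\[
d_0=\prod_{n\ge1}\frac{1+\beta t^{n+\delta_\infty}}{1+t^{n+\delta_\infty}}
\prod_{n\ge0}\frac{1+\beta^{-1}t^{n-\delta_\infty}}{1+t^{n-\delta_\infty}}
=\lim_{N\to\infty}\E\,\beta^{\,k_N-L_N-1/2}.
\]
The determinant $d_i$ now depends only on $z_i$ and $\chi_i$, and the fields
$\chi_i$ are independent. Define $\varpi$ by
\begin{equation}\label{varpi}
\hat\varpi(z)=\sum_{\eta\in\Z+1/2}\varpi(\eta)z^{1/2-\eta}
=\frac{\E\det\big[(Q+zP)^{-1}(1+zM_+-\rme^{\chi}M_-\rme^{-\chi})\big]}
{\prod_{n\ge1}(1+t^n)^2}.
\end{equation}
Here $\chi=\chi_1$, and $M_\pm$ stand for the operators $(M_\pm^T)^\ins$, that
is,
\[
M_+u^n=\min(1,t^{-n})u^n,\qquad M_-u^n=\mathbf 1_{n\ge1}(1-t^n)u^n.
\]
The function $\varpi$ depends only on $t$. It is real, because the law of
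$\chi$ is invariant under conjugation of its coefficients.

As $\varepsilon\to0$, the operator in \eqref{varpi} tends to $1$ plus $z$ times
the projection onto the constants. The bound \eqref{weyl} holds for it with $C_1$
independent of $\varepsilon$. Hence $\hat\varpi$ is holomorphic, and
\begin{equation}\label{onez}
\hat\varpi(z)\to1+z\qquad\text{uniformly for }\tfrac12\le|z|\le2.
\end{equation}
In particular $\varpi$ is summable, and it is close in $\ell^1$ to the indicator
of $\{\pm\frac12\}$.

We have shown that \eqref{final} tends to the coefficient of
$\prod_iz_i^{k_N-H_i}$ in
\[
d_0\,\mathcal F(z_1,\dots,z_m)\prod_i\hat\varpi(z_i).
\]
This says that each term of \eqref{main} tends to zero.

To obtain the convergence of the sum, it remains to show that $H(p_i)-k_N$ is
tight. Since $c\ge\max(a,b)$, the logarithm of a vertex weight is a sum of
concave functions of the two diagonal height differences. The weight of a height
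function is therefore log-supermodular. Apply the four functions theorem
\cite{AD} to the families
\[
\{H-2:H(p)=k+2\},\qquad\{H:H(p)=k-2\}.
\]
Their pointwise maxima are DWBC configurations with the value $k$ at $p$. So are
their pointwise minima, after adding $2$. Thus
\[
\Prob(H(p)=k+2)\,\Prob(H(p)=k-2)\le\Prob(H(p)=k)^2,
\]
and the law of $H(p)$ is log-concave on an interval of its parity class. The
pointwise limit of the law of $H(p)-k_N$ is summable, and by \eqref{onez} it is
not zero. Log-concavity then gives geometric tails, uniformly in $N$. This proves
\eqref{main}.

\subsection{The local level}

We now prove Theorem~\ref{TW}, together with the positivity and the normalization
of $\varpi$. We need \eqref{main} only for $m\le4$, and we choose
$\varepsilon_1$ and all the $\varepsilon_0$ small enough for these cases.

Let $p$ be an edge or a reference sequence. For a bounded function
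$F\colon\Z\to\mathbb R$, let $\overline F$ be the average of $F(H-k_N)$ over the
$2w_N$ faces which define $\mathcal L(p)$. For $d\in\Z+\frac12$ put
\[
F[d]=\tfrac12\sum_{k\in\Z}\varpi(k-d)F(k).
\]
Let $\mathsf L$ be the limit in distribution of $L_N-k_N-\cN$. It takes every
value in $\Z+\frac12$ with positive probability.

Choose up to four of the $2w_N$ faces independently and uniformly. Their mutual
distances tend to infinity in probability, and their parities are independent and
uniform. Hence \eqref{main} gives
\begin{equation}\label{moments}
\E\big(\overline{F_1}\cdots\overline{F_n}\big)\to
\E\big(F_1[\mathsf L]\cdots F_n[\mathsf L]\big),\qquad n\le4.
\end{equation}
The same holds when some of the averages are taken at $p$ and the others at
$p_*$, each with its own variable $\mathsf L$.

If $F$ is the indicator of $2\Z$, then $\overline F=\frac12$. So
$\E(F[\mathsf L]-\frac12)^2=0$, and $F[d]=\frac12$ for every $d$. This is the
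normalization of $\varpi$.

In particular $\hat\varpi(-1)=0$. By \eqref{onez}, this zero is simple and is the
only one in $\frac23\le|z|\le\frac32$. The Laurent coefficients of
$1/\hat\varpi$ in $\frac23<|z|<1$ are therefore bounded. They give, for each $d$,
a bounded function $F_d$ such that
\[
F_d[d']=\mathbf 1_{d'=d}.
\]
Put $X_d=\overline{F_d}$. By \eqref{moments}, for every bounded $F$,
\[
\E X_d\to\Prob(\mathsf L=d),\qquad\E(X_d^2-X_d)^2\to0,\qquad
\E\,X_d^2\big(\overline F-F[d]\big)^2\to0.
\]
Thus $X_d$ is asymptotically the indicator of the event
$\Omega_d=\{X_d>\frac12\}$, whose probability tends to
$\Prob(\mathsf L=d)>0$. On this event $\overline F\to F[d]$ in probability.

Taking for $F$ the indicator of a point, we get $\varpi\ge0$. This completes the
proof of Theorem~\ref{airy}.

Take next for $F$ the indicator of $\{d\pm\frac12\}$. Then $F[d]>\frac34$ by
\eqref{onez}. Hence, up to an event of vanishing probability, $\Omega_d$ is
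contained in $\{\mathcal L(p)=k_N+d\}$. The latter events are disjoint, and
$\sum_d\Prob(\mathsf L=d)=1$. So the two events coincide asymptotically, and the
local level exists with probability tending to one.

Let $X^*_{d'}$ be the corresponding variables at $p_*$. Then
\begin{align*}
\Prob\big(\mathcal L(p)=k_N+d,\ \mathcal L(p_*)=k_N+d'\big)
&=\E X_dX^*_{d'}+o(1)\\
&=\Prob(L_N=k_N+d')\,\Prob(\cN=d'-d)+o(1).
\end{align*}
The limits sum to one, so $\mathcal L(p_*)-\mathcal L(p)$ converges in
distribution to $\cN$. Since
$\Prob(\cN=0)=\Prob(\mathcal A_1(\tau)\le\xi+\tau^2)=F_2(\xi+\tau^2)$,
Theorem~\ref{TW} is proved.

\section{Conclusion}

The three terms of the height in Theorem~\ref{airy} come from three factors of
one determinant. The Izergin kernel gives the level of the antiferroelectric
region, the kernels $M_\pm$ give the thermal noise, and the Hankel operators at
the double saddle point give the Airy lines. The interaction between the paths
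determines the curve, its scales and the law of the noise. It does not affect the
limiting law of the steps, because the Gaussian average sets the fields
$\varphi_i$ to zero.

Theorem~\ref{exact} holds for all $\Delta<-1$, but we have proved the asymptotic
results only for large $c$. The threshold depends on the distance from the cusps
of the curve, and in Theorem~\ref{airy} also on the number of points. We used the
smallness of $\varepsilon$ to place the contours in the domain of the fields, to
verify the saddle-point inequalities, and to integrate the bound \eqref{weyl}.
The formulas \eqref{ABR}, \eqref{curve} and \eqref{LN} involve no approximation,
and we expect both theorems to hold throughout the regime.

We have not evaluated \eqref{varpi} in closed form. Omitting $\chi$ from it gives
$\varpi(\eta)\propto t^{\eta^2/2}$, with the correct normalization. This suggests
that the average over $\chi$ has no effect, but we do not have a proof.

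\end{document}
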